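\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Span}[1]{\langle #1 \rangle}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ccc}{\boldsymbol{c}}
\newcommand{\eee}{\boldsymbol{e}}
\newcommand{\uuu}{\boldsymbol{u}}
\newcommand{\xxx}{\boldsymbol{x}}
\newcommand{\yyy}{\boldsymbol{y}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{\bf Codes with Asymptotically Good Powers\\ over Every Finite Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent
We show that for every $t$ there are arbitrarily long binary linear codes
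of constant rate whose $t$-th componentwise powers have constant relative
distance. This answers a question of Randriambololona, who settled the case
$t=2$. The relative distance can be brought arbitrarily close to $2^{-t}$,
which is best possible, and we find the corresponding limit over every
finite field.
\end{abstract}

\vspace{3ex}

\noindent
Throughout this note, vectors over a field $K$ are multiplied one coordinate
at a time:
$$
(x_1,x_2,\ldots,x_n)\,(y_1,y_2,\ldots,y_n)
\ = \ (x_1y_1,\,x_2y_2,\,\ldots,\,x_ny_n).
$$
For $X \subseteq K^n$, we write $X^t$ for the set of all products of $t$
elements of $X$, repetitions allowed, and $\Span{X^t}$ for its linear span.
If $C$ is a linear code, then $\Span{C^t}$ is called the \emph{$t$-th power}
of $C$.

Rao and Vardy~\cite{RV} bounded the redundancy of PIR codes by writing every
vector of a basis as a sum of products from a set $X$. This forces
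$\Span{X^2}$, and hence $X$, to be large. A similar step appears in our
construction. Our set $X$ will come from algebraic functions with very few
poles, and every unit vector will lie in $\Span{X^r}$ for a constant $r$. The
products then span a large space, although they still have few poles. Three
elementary lemmas are needed, of which the first two are classical.

\begin{lemma}
\label{group}
Let $K$ be a field of characteristic $p$, let $U$ be a finite $p$-group, and
let $(y_h)_{h \in U}$ be a vector in $K^U$ whose coordinates have a nonzero
sum. Then every unit vector of $K^U$ is a linear combination of the
translates $(y_{hg})_{h\in U}$, where $g \in U$.
\end{lemma}

\begin{proof}
Otherwise the square matrix $[y_{hg}]$ is singular, so some nonzero vector
$(c_g)_{g\in U}$ satisfies $\sum_g y_{hg}c_g = 0$ for all $h$. For each
$a \in U$, the vector $(c_{ag})_{g \in U}$ satisfies the same equations. The
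$\F_p$-span of these vectors is a finite set of size divisible by $p$, on
which $U$ acts by translation. Hence the number of fixed points is divisible
by $p$, and there is a fixed point other than zero. This is a nonzero
constant solution, which gives $\sum_g y_g = 0$, a contradiction.
\end{proof}

\begin{lemma}
\label{reciprocal}
Let $\psi$ be a polynomial over a field, with $\psi(0)=0$ and derivative
$\psi'=1$. If $w \ne 0$, then the sum of $1/u$ over all solutions of
$\psi(u)=w$ in an algebraic closure is equal to $1/w$.
\end{lemma}

\begin{proof}
The roots of $\psi - w$ are simple and nonzero. Its logarithmic derivative at
$0$ equals both $-\sum 1/u$ and $-1/w$.
\end{proof}

\begin{lemma}
\label{carry}
Let $q \ge 2$ and $s,t \ge 1$ be integers, let $r = t(s+t)$, and let
$1 \le \mu \le q^r-1$. There is a set $I \subset \Z_r$ of $s$ cyclically
consecutive residues with the following property. If $1 \le j \le t$ and
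$e_1,\ldots,e_j \in \Z_r$ satisfy
\begin{equation}
\label{congruence}
q^{e_1} + q^{e_2} + \cdots + q^{e_j} \ \equiv \ \mu \pmod{q^r-1},
\end{equation}
then none of $e_1,\ldots,e_j$ belongs to $I$.
\end{lemma}

\begin{proof}
We may assume that \eqref{congruence} has a solution. Let $S \subseteq \Z_r$
be the set of positions of the nonzero digits of $\mu$ in base $q$. Given any
solution, place a token at each of $e_1,\ldots,e_j$. As long as some position
holds at least $q$ tokens, merge $q$ of them into one token at the next
position modulo $r$. This preserves \eqref{congruence}, and it happens at most
$t-1$ times. At the end, the token counts are the digits of an integer between
$1$ and $q^r-1$, which must be $\mu$. Thus $1 \le |S| \le t$, and every $e_i$
lies in $S - \{0,1,\ldots,t-1\}$. Since $r = t(s+t)$, some $a \in S$ is
followed by at least $s+t-1$ consecutive residues outside $S$. Take
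$I = \{a+1,\ldots,a+s\}$.
\end{proof}

\vspace{1ex}
Our subject is the minimum distance of the powers of a code. Let $d(C)$ denote
the minimum distance of $C$, and let $q$ be a power of a prime $p$. The
following quantity was studied in~\cite{R13,R15}.

\begin{definition}
Let $\delta_q(t)$ be the supremum of all $\delta \ge 0$ for which there exist
$R>0$ and linear codes $C \subseteq \F_q^n$, of arbitrarily large length $n$,
with $\dim C \ge Rn$ and $d(\Span{C^t}) \ge \delta n$.
\end{definition}

Thus $\delta_q(t)>0$ means that a family of codes and the family of their
$t$-th powers can both be asymptotically good. Powers of codes arise in secret
sharing, multiplication algorithms, and decoding; see the
surveys~\cite{CR,R15}. The Gilbert--Varshamov and Plotkin bounds give
$\delta_q(1) = 1-1/q$. Algebraic geometry codes give
$\delta_q(t) \ge 1 - t/A(q)$, where $A(q)$ is Ihara's constant. Since
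$A(q) \le \sqrt{q}-1$ by the Drinfeld--Vl\u{a}du\c{t} bound, this says nothing
unless $q > (t+1)^2$. Randriambololona~\cite{R13} proved that $\delta_q(2)>0$
for all $q$, with $\delta_2(2) \ge 0.0035$. He asked whether there are good
binary codes with good cubes and, more generally, whether all powers can be
reached over a fixed field~\cite{R13,R15}. As far as we know, both questions
have remained open. The known reductions of the field size for secret
sharing~\cite{CCCX} and for quantum codes~\cite{GG,Ng} preserve the ability to
recover products of messages, but they do not bound the distance of the
entire power.

To state the answer, write $t-1 = a(q-1)+b$ with $0 \le b < q-1$, and put
$$
\theta_q(t) \ = \ \frac{(q-1)(q-b)}{q^{a+2}}.
$$
In particular, $\theta_2(t)=2^{-t}$. This constant comes from S{\o}rensen's
theorem on the distance of projective Reed--Muller codes~\cite{So}, which we
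use in the following form. For $l > t$, consider the homogeneous polynomials
of degree $t$ in $l$ variables over $\F_q$ that do not vanish on all of
$\F_q^l$. The least number of points of $\F_q^l$ at which such a polynomial is
nonzero is exactly $\theta_q(t)\,q^l$.

\begin{theorem}
\label{main}
Let $q$ be a prime power, let $t \ge 1$, and let $0<\eps<1$. Choose an integer
$s \ge 1$ with $2t^2(s+t)\,q^{-s} \le \eps$, and put $r = t(s+t)$. Then there
are linear codes $C \subseteq \F_q^n$, of arbitrarily large length $n$, such
that
$$
\dim C \ \ge \ q^{-r^2-r}\,n
\qquad\text{and}\qquad
d\bigl(\Span{C^j}\bigr) \ \ge \ (1-\eps)\,\theta_q(j)\,n
\quad\text{for } j = 1,2,\ldots,t.
$$
\end{theorem}

As in~\cite{R13}, we will concatenate an algebraic geometry code over $\F_Q$,
where $Q=q^r$, and keep track of products twisted by the Frobenius map. For
$t$ factors, this requires a curve with $N$ rational points and a divisor $D$
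such that $N/\deg D$ exceeds roughly $Q^{1-1/t}$. If the dimension of the
Riemann--Roch space $\cL(D)$ is to be guaranteed by Riemann's inequality, then
$\deg D$ must exceed the genus, so $N/\deg D$ is asymptotically below
$\sqrt{Q}$. This is the obstacle at $t=3$. The next lemma avoids it by
obtaining the dimension from products, with no reference to the genus. Its
proof uses only standard facts on function fields~\cite{St} and Newton
polygons.

\begin{lemma}
\label{curves}
Let $r \ge 2$ and $Q = q^r$. For arbitrarily large $N$, there is a function
field $E/\F_Q$ with distinct places $P_1,\ldots,P_N$ of degree one, and a
divisor $D \ge 0$ whose support avoids these places, such that
$$
\deg D \ \le \ \frac{rN}{q^{r-1}-1}
\qquad\text{and}\qquad
\dim_{\F_Q} \cL(D) \ \ge \ q^{-r^2} N.
$$
\end{lemma}

The fields themselves are not new. The polynomial \eqref{phi} below defines
one of the families of Drinfeld modules behind the towers of Bassa, Beelen,
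Garcia, and Stichtenoth~\cite{BBGS}, and Galois towers of this kind were
studied by Gekeler~\cite{Ge}. Products of reciprocals of torsion points, and
the free modules over $p$-groups that they generate, appear in Pink's work on
Drinfeld cusp forms~\cite{Pi}. What we add is that, on these particular
curves, such products yield divisors with the parameters above.

\begin{proof}[Proof of Lemma~\ref{curves}]
Let $F = \F_Q(z)$ be the rational function field, put $m = q^{r-1}$, and let
\begin{equation}
\label{phi}
\phi(Y) \ = \ Y + zY^m - Y^Q.
\end{equation}
The $i$-fold iterate $\phi^i$ is an $\F_q$-linear polynomial of degree $Q^i$
over $\F_Q[z]$, with derivative $1$ and leading coefficient $\pm1$. Its roots
in an algebraic closure of $F$ therefore form an $\F_q$-space $W_i$ of size
$Q^i$, and $W_1 \subset W_2 \subset \cdots$. Fix $k \ge 2$, and consider the
Galois extensions
$$
K_1 \ = \ F(W_1)
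\qquad\text{and}\qquad
K \ = \ F(W_k)
$$
of $F$. Since $\Gal(K_1/F)$ acts faithfully and $\F_q$-linearly on $W_1$, we
have $[K_1:F] \le q^{r^2}$.

We regard $W_k$ as a module over $A = \F_q[T]/(T^k)$, with $T$ acting as
$\phi$. Fix a basis $w_1,\ldots,w_r$ of $W_1$ over $\F_q$, and let
$$
\Omega \ = \ \bigl\{\, (u_1,\ldots,u_r) \,:\,
\phi^{k-1}(u_i) = w_i \text{ for all } i \,\bigr\} \ \subset \ W_k^r.
$$
Every $\uuu \in \Omega$ is a basis of $W_k$ over $A$. Indeed, a nontrivial
relation among $u_1,\ldots,u_r$, multiplied by a suitable power of $T$, would
become a nontrivial $\F_q$-linear relation among $w_1,\ldots,w_r$; moreover
$|A|^r = |W_k|$. Let $U$ be the group of $A$-automorphisms of $W_k$ that fix
$W_1$ pointwise. This group preserves $\Omega$. Given two elements of
$\Omega$, there is a unique $A$-automorphism taking one to the other, and it
fixes each $w_i = T^{k-1}u_i$. Thus $U$ acts simply transitively on $\Omega$.
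In particular, $|U| = Q^{r(k-1)}$ is a power of $p$. Restriction to $W_k$
identifies $H = \Gal(K/K_1)$ with a subgroup of $U$.

We come to the product argument. For each nonzero $u \in W_k$, let
$\xxx_u = \bigl(1/h(u)\bigr)_{h \in U}$, and let $X \subset K^U$ be the set of
these vectors. For $\uuu \in \Omega$, put $\pi(\uuu) = 1/(u_1u_2\cdots u_r)$,
so that
\begin{equation}
\label{products}
\xxx_{u_1}\xxx_{u_2}\cdots\,\xxx_{u_r}
\ = \ \bigl(\pi(h\uuu)\bigr)_{h\in U} \ \in \ X^r.
\end{equation}
Since $\Omega$ is a Cartesian product, Lemma~\ref{reciprocal} shows that the
coordinates of this vector add up to
$$
\sum_{\uuu' \in \Omega} \pi(\uuu')
\ = \ \prod_{i=1}^r \ \sum_{\phi^{k-1}(u) = w_i} \frac1u
\ = \ \frac{1}{w_1w_2\cdots w_r} \ \ne \ 0.
$$
The translate of \eqref{products} by $g \in U$ is the product that corresponds
to $g\uuu \in \Omega$. By Lemma~\ref{group}, every unit vector of $K^U$ is
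therefore a linear combination of the products \eqref{products}. Now keep only
the coordinates $h \in H$. These $h$ are field automorphisms, so
$\pi(h\uuu) = h(\pi(\uuu))$. It follows that $|H|$ of the vectors
$\bigl(h(\pi(\uuu))\bigr)_{h \in H}$ are linearly independent over $K$. A
$K_1$-linear relation among the corresponding elements $\pi(\uuu)$ would also
hold among these vectors. As $|H| = [K:K_1]$, we conclude that
\begin{equation}
\label{spanning}
\text{the elements $\pi(\uuu)$, for $\uuu \in \Omega$, span $K$ over $K_1$.}
\end{equation}

Next, we bound the poles of these elements. We claim that for the valuation
$v$ at any place of $K$, and any nonzero $u \in W_k$,
\begin{equation}
\label{poles}
v(u) \ \le \ \frac{\max\{0,-v(z)\}}{m-1}.
\end{equation}
If this fails, then both $v(zu^m)$ and $v(u^Q)$ exceed $v(u)$, and so
$v(\phi(u)) = v(u)$. Repeating the argument gives $v(\phi^k(u)) = v(u)$, which
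is impossible because $\phi^k(u)=0$.

To find the rational places, let $P$ be any place of $K$ above the place $z=0$
of $F$. The elements of $W_k$ are integral over $\F_Q[z]$, so by \eqref{poles}
the nonzero ones are units at $P$. Since $W_k$ is an additive group, its
elements are distinct modulo $P$. Hence the inertia group of $P$ over $F$ is
trivial, and the decomposition group is generated by the Frobenius
automorphism $\sigma$. For $u \in W_k$, we have
$$
\sigma(u) \ \equiv \ u^Q \ \equiv \ u - \phi(u) \pmod{P}.
$$
Both $\sigma(u)$ and $u-\phi(u)$ lie in $W_k$, so they are equal. In other
words, $\sigma$ acts on $W_k$ as $1-T$. It follows that $\sigma$ does not
depend on $P$, and that it fixes $K_1$. Its order is at most $pk$, because
$(1-T)^{p^i} = 1$ in $A$ whenever $p^i \ge k$. Let $E \supseteq K_1$ be the
fixed field of $\sigma$, and let $N = [E:F]$. Then $E$ is the decomposition
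field of every place of $K$ above $z=0$. Thus $z=0$ splits completely in $E$,
into places $P_1,\ldots,P_N$ with residue field $\F_Q$. In particular, $\F_Q$
is the full constant field of $E$, and the pole divisor $(z)_\infty$ of $z$ in
$E$ has degree $N$.

Let $D$ be obtained from $\frac{r}{m-1}(z)_\infty$ by rounding each
coefficient down. Then $D \ge 0$, its support avoids $P_1,\ldots,P_N$, and
$\deg D \le rN/(m-1)$. For $\uuu \in \Omega$, the trace $\Tr_{K/E}\,\pi(\uuu)$
is a sum of elements $\pi(\sigma^i\uuu)$, each of which is a product of $r$
reciprocals of nonzero elements of $W_k$. Inequality \eqref{poles} is
unaffected by rescaling $v$, so it shows that this trace belongs to $\cL(D)$.
The map $\Tr_{K/E}$ is $K_1$-linear and onto. By \eqref{spanning}, these
traces therefore span $E$ over $K_1$. Hence $[E:K_1]$ of them are linearly
independent over $K_1$, and thus over $\F_Q$. This gives
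$$
\dim_{\F_Q} \cL(D) \ \ge \ [E:K_1] \ = \ \frac{N}{[K_1:F]} \ \ge \ q^{-r^2}N.
$$

It remains to show that $N \to \infty$ as $k \to \infty$. Let $v$ be the
valuation at a pole of $z$ in $K$, scaled so that $v(z)=-1$. Every positive
value of $v$ is then at least $1/[K:F]$. We construct elements $y_i \in W_i$,
for $i = 1,\ldots,k$, with $-1 \le v(y_i) < 1/(m-1)$. The Newton polygon of
$\phi(Y)/Y$ has vertices $(0,0)$, $(m-1,-1)$, $(Q-1,0)$, so there is a root
$y_1$ with $v(y_1) = -1/(Q-m)$. Given $y_i$ with $i<k$, put
$\lambda = v(y_i)$. The Newton polygon of $\phi(Y)-y_i$ is the lower convex
hull of
$$
(0,\lambda), \qquad (1,0), \qquad (m,-1), \qquad (Q,0).
$$
The line through the first and third points passes below the second because
$(m-1)\lambda<1$, and below the fourth because $\lambda \ge -1$. Hence there
is a root $y_{i+1} \in W_{i+1}$ with $v(y_{i+1}) = (1+\lambda)/m$, and this
value is again in the required range. The numbers $\gamma_i = 1-(m-1)v(y_i)$
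are positive values of $v$, and they satisfy $\gamma_1 \le 2$ and
$\gamma_{i+1} = \gamma_i/m$. Therefore $[K:F] \ge m^{k-1}/2$, and
$N \ge m^{k-1}/(2pk)$. This tends to infinity, since $m \ge 2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $E$, $D$, and $P_1,\ldots,P_N$ from Lemma~\ref{curves}, with
$r = t(s+t)$. Then $\deg D \le 2rq^{1-r}N$. By the choice of $s$, the divisor
$D' = t\,q^{r-s-1}D$ satisfies
\begin{equation}
\label{degree}
\deg D \ \le \ \deg D' \ \le \ 2tr\,q^{-s}N \ \le \ \eps N.
\end{equation}
Let $\Tr$ now denote the trace from $\F_Q$ to $\F_q$. The code $C$ has length
$n = NQ$, and consists of the vectors
$$
\Bigl(\, \Tr\bigl(\alpha f(P_i)\bigr) \,\Bigr)_{1 \le i \le N,\ \alpha\in\F_Q}
\qquad\text{for } f \in \cL(D).
$$
We refer to the $Q$ coordinates with a given $i$ as the $i$-th block. By
\eqref{degree}, a nonzero $f \in \cL(D)$ cannot vanish at all the $P_i$, so it
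yields a nonzero vector. Hence $C$ is linear over $\F_q$, of dimension
$r\dim_{\F_Q}\cL(D) \ge q^{-r^2-r}n$.

Let $1 \le j \le t$, and let $\ccc$ be a nonzero vector in $\Span{C^j}$. There
are finitely many functions $f_{\nu,1},\ldots,f_{\nu,j} \in \cL(D)$ such that
\begin{equation}
\label{word}
c_{i,\alpha} \ = \ \sum_\nu \,
\Tr\bigl(\alpha f_{\nu,1}(P_i)\bigr) \cdots
\Tr\bigl(\alpha f_{\nu,j}(P_i)\bigr).
\end{equation}
We represent $\Z_r$ by $\{0,1,\ldots,r-1\}$, and for
$\eee = (e_1,\ldots,e_j) \in \Z_r^j$ we put
$$
G_{\eee} \ = \ \sum_\nu f_{\nu,1}^{\,q^{e_1}} \cdots f_{\nu,j}^{\,q^{e_j}}.
$$
Let $B_\mu$ be the set of all $\eee \in \Z_r^j$ that satisfy
\eqref{congruence}. Expanding the traces in \eqref{word} and using
$\alpha^Q=\alpha$, we obtain
\begin{equation}
\label{expansion}
c_{i,\alpha} \ = \ \sum_{\mu=1}^{Q-1} \beta_{i,\mu}\,\alpha^\mu,
\qquad\text{where}\qquad
\beta_{i,\mu} \ = \sum_{\eee \in B_\mu} G_{\eee}(P_i).
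\end{equation}
This is a polynomial in $\alpha$ of degree less than $Q$. Thus the $i$-th
block of $\ccc$ is nonzero if and only if $\beta_{i,\mu} \ne 0$ for some
$\mu$.

Since $\ccc$ is nonzero, we can fix $\mu$ so that $\beta_{i,\mu} \ne 0$ for at
least one $i$. Let $I$ be the set given by Lemma~\ref{carry} for this $\mu$,
and choose $\kappa \in \Z_r$ with $I+\kappa = \{r-s,\ldots,r-1\}$. Write
$\eee+\kappa$ for the result of adding $\kappa$ to every entry of $\eee$,
modulo $r$. For all $\eee \in B_\mu$, the entries of $\eee+\kappa$ are at most
$r-s-1$. As $D \ge 0$, it follows that
$$
G \ = \sum_{\eee \in B_\mu} G_{\eee+\kappa} \ \in \ \cL(D').
$$
The values of the functions $f_{\nu,1},\ldots,f_{\nu,j}$ at $P_i$ lie in
$\F_Q$, so $G(P_i) = \beta_{i,\mu}^{\,q^\kappa}$ for all $i$. In particular,
$G \ne 0$. By \eqref{degree}, the function $G$ has at most $\eps N$ zeros, and
so at least $(1-\eps)N$ blocks of $\ccc$ are nonzero.

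Finally, \eqref{word} shows that each block lists the values of a homogeneous
polynomial of degree $j$ in the $r$ coordinates of $\alpha$ over $\F_q$. Since
$r>j$, S{\o}rensen's theorem shows that a nonzero block has weight at least
$\theta_q(j)\,Q$. The weight of $\ccc$ is therefore at least
$(1-\eps)\,\theta_q(j)\,NQ$.
\end{proof}

\vspace{1ex}
Plotkin's averaging argument shows that the constant $\theta = \theta_q(t)$ in
Theorem~\ref{main} cannot be improved. Let $C \subseteq \F_q^n$ be any linear
code of dimension $k \ge 1$. Put $l = t+1$, and let $\Phi$ be a homogeneous
polynomial of degree $t$ that is nonzero at exactly $\theta q^l$ points of
$\F_q^l$. Choose $\ccc_1,\ldots,\ccc_l \in C$ independently and uniformly. The
vector $\Phi(\ccc_1,\ldots,\ccc_l)$ lies in $\Span{C^t}$, and its expected
weight is at most $\theta n$. Its coordinates on an information set of $C$ are
independent, and each is nonzero with probability $\theta$. So the vector is
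zero with probability at most $(1-\theta)^k$, and
$$
d\bigl(\Span{C^t}\bigr) \ \le \ \frac{\theta n}{1-(1-\theta)^k}.
$$
Letting $k \to \infty$ here and $\eps \to 0$ in Theorem~\ref{main}, we find
that for all prime powers $q$ and all $t \ge 1$,
\begin{equation}
\label{exact}
\delta_q(t) \ = \ \theta_q(t),
\qquad\text{and in particular}\qquad
\delta_2(t) \ = \ 2^{-t}.
\end{equation}
For binary squares, \eqref{exact} replaces the lower bound $0.0035$
of~\cite{R13} by the exact value $1/4$.

The rate guaranteed by Theorem~\ref{main} is very small, namely $q^{-O(t^4)}$
for fixed $\eps$. Some decay with $t$ is unavoidable, since the Singleton
bound for products~\cite{R13b} limits the rate of codes with good $t$-th
powers to $1/t$. We have not determined the best rate at a given relative
distance below $\theta_q(t)$.

\end{document}
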